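\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\ol}{\overline}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Small solutions to cubic NLS systems]
{Global existence and blow-up of small solutions to systems of cubic nonlinear Schr\"odinger equations in one space dimension}
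\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Nonlinear Schr\"odinger system, Small data blow-up, Weak null condition, Long-range scattering, Matrix representation}
\subjclass[2020]{Primary 35Q55, Secondary 35B40, 35B44}

\begin{abstract}
We consider gauge invariant systems of cubic nonlinear Schr\"odinger equations on the line, with any number of components. Outside a nowhere dense null set of complex coefficients, we prove that all small localized solutions are global if and only if all solutions of the limit ODE system are global. The main step is the construction of blow-up solutions with arbitrarily small Schwartz data, without any structural assumption on the ODE dynamics. For the twelve-parameter family of two-component systems with real coefficients, we give an explicit algebraic condition which is necessary and sufficient for all small solutions to be global and bounded in $L^2$, and we determine their possible asymptotic profiles. Almost every system of this family which violates the condition has small blow-up solutions.
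\end{abstract}

\maketitle

\section{Introduction}

We study small solutions to the Cauchy problem for the system of cubic nonlinear Schr\"odinger (NLS) equations
\begin{equation}\label{NLS}
\left\{
\begin{aligned}
&i\pt_tu+\tfrac12\pt_x^2u=F(u),&&t>0,\ x\in\R,\\
&u(0,x)=u_0(x),&&x\in\R.
\end{aligned}
\right.
\end{equation}
Here $u$ takes values in $\C^N$ and $F_j(z)=\sum_{k,l,m}c_{jklm}z_kz_l\ol{z_m}$ with complex constants $c_{jklm}$. We pay special attention to the case where $N=2$ and
\begin{equation}\label{two}
\begin{aligned}
F_1&=c_1|u_1|^2u_1+c_2|u_1|^2u_2+c_3u_1^2\ol{u_2}+c_4u_1|u_2|^2+c_5\ol{u_1}u_2^2+c_6|u_2|^2u_2,\\
F_2&=c_7|u_1|^2u_1+c_8|u_1|^2u_2+c_9u_1^2\ol{u_2}+c_{10}u_1|u_2|^2+c_{11}\ol{u_1}u_2^2+c_{12}|u_2|^2u_2
\end{aligned}
\end{equation}
with real $c_1,\dots,c_{12}$. Masaki, Segata and Uriya \cite{MSU} proposed to find every type of large time behavior which occurs in this family.

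The cubic power is the borderline of long-range scattering in one dimension. For the single equation with $F(u)=\lambda|u|^2u$, small solutions undergo modified scattering if $\lambda\in\R$ (see \cite{O,HN}), and they decay faster than free solutions if $\Im\lambda<0$ (see \cite{Sh}). If $\Im\lambda>0$, Sunagawa \cite{Su} gave a lower bound of the form $\exp(c\eps^{-2})$ for the lifespan of localized solutions of size $\eps$. Blow-up solutions of such amplifying equations were constructed in \cite{CMZ,CHM,KM,Ki}. Those of Kita \cite{Ki} are small in $L^2$. This norm is subcritical for the scaling, so smallness in a weighted space is a different matter.

For a system, one expects $t^{1/2}e^{-ix^2/2t}u(t,x)$ to follow, along each ray and in the time $s=\log t$, a solution of the \emph{limit ODE system}
\begin{equation}\label{ODE}
i\frac{d\alpha}{ds}=F(\alpha).
\end{equation}
We denote its flow by $\Phi_s$. We call \eqref{ODE} \emph{stable} if its solutions are global forward in time and there is $M$ such that $|\Phi_s(z)|\le M|z|$ for all $z\in\C^N$ and $s\ge0$. Under a boundedness condition of this kind, the expectation was justified by Katayama and Sakoda \cite{KS}.

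Let us recall what is known about particular systems. Stability holds when a positive Hermitian form is conserved or dissipated (see \cite{LS,KS}), and Masaki \cite{M1} integrated \eqref{ODE} for fifteen classes of systems \eqref{two} with a conserved form. Further sufficient conditions for the stability of \eqref{two} were obtained from a quartic conserved quantity in \cite{M2} and from non-polynomial ones in \cite{MSU2}. They are expressed through a $3\times3$ matrix introduced in \cite{MSU}. Global solutions with slower decay were found for some triangular systems in \cite{MSU,KMSU} and, for exponentially decaying data, for an integrable system in \cite{MSU3}.

These works give sufficient conditions and examples. Our purpose is to give conditions which are also necessary. The first question is whether blow-up for \eqref{ODE} forces blow-up of small localized solutions to \eqref{NLS}. This is the converse part of the weak null heuristic, which Lindblad and Rodnianski \cite{LR} introduced for wave equations. The second question is which of the systems \eqref{two} are stable. We answer the first for almost all systems, and the second completely.

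\subsection{Main results}
Let $H^{0,m}=\{\phi:\langle x\rangle^m\phi\in L^2(\R)\}$, and let $\cS$ be the Schwartz space. We write $[0,T_{\max})$ for the maximal interval of existence of the $L^2$-solution to \eqref{NLS}.

Put $g(z)=\Im\sum_jF_j(z)\ol{z_j}$. After a change of time, the direction $z=\alpha/|\alpha|$ of a solution to \eqref{ODE} obeys
\begin{equation}\label{sphere}
\frac{dz}{d\theta}=-iF(z)-g(z)z,\qquad |z|=1,
\end{equation}
and $g(z)$ is the growth rate of $\log|\alpha|$. We define
\[
\Lambda(F)=\max\Big\{\int g\,d\mathfrak m\ :\ \mathfrak m\text{ is an invariant probability measure of \eqref{sphere}}\Big\}.
\]
The sign of this number decides global existence.

\begin{theorem}\label{T1}
Let $N\ge1$.
\begin{enumerate}
\item[(i)] If $\Lambda(F)>0$, then there exist $\sigma_*,\eps_0>0$ and a bounded family $\{\phi_\eps\}_{0<\eps<\eps_0}$ in $\cS$ such that the solution with $u_0=\eps\phi_\eps$ satisfies
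\[
T_{\max}=\eps^{-2}\exp(\sigma_*\eps^{-2}),\qquad \lim_{t\uparrow T_{\max}}\|u(t)\|_{L^2}=\infty.
\]
\item[(ii)] If $\Lambda(F)<0$, then every solution with $\|u_0\|_{H^{0,1}}$ sufficiently small is global, and $\|u(t)\|_{L^\infty}\lesssim(t\log t)^{-1/2}$ for $t\ge2$.
\item[(iii)] The set $\{\Lambda=0\}$ is nowhere dense and has Lebesgue measure zero in the space of complex coefficients. Outside this set, \eqref{NLS} has global solutions for all sufficiently small $u_0\in H^{0,1}$ if and only if every solution to \eqref{ODE} is global forward in time.
\end{enumerate}
\end{theorem}

\begin{remark}
The main assertion is (i). As in Cazenave, Martel and Zhao \cite{CMZ} and Cazenave, Han and Martel \cite{CHM}, we solve the equation backward from an approximate solution modeled on ODE blow-up. For a general system, however, the dynamics of \eqref{sphere} is unknown. The ODE solution may have many unstable directions, and its blow-up rate is self-similar only up to a subpolynomial factor. Errors can then be amplified by more than any power of the time to blow-up. We obtain an exponentially small error by replacing $\pt_x^2$ with a one-sided difference operator of increasing order, and by solving the resulting equation in a Gevrey class.
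\end{remark}

The next theorem holds without any exceptional set.

\begin{theorem}\label{T2}
Let $N\ge1$. All solutions to \eqref{NLS} with sufficiently small data in $H^{0,1}$ are global and bounded in $L^2$ if and only if \eqref{ODE} is stable. More precisely:
\begin{enumerate}
\item[(i)] Suppose that \eqref{ODE} is stable. If $\eps=\|u_0\|_{H^{0,1}}$ is small, then $u$ is global, $\|u(t)\|_{L^2}+t^{1/2}\|u(t)\|_{L^\infty}\lesssim\eps$ for $t\ge1$, and there is $W\in L^2\cap L^\infty$ such that
\begin{equation}\label{asym}
u(t,x)=t^{-\frac12}e^{\frac{ix^2}{2t}}\Phi_{\log t}\Big(W\Big(\frac xt\Big)\Big)+O(t^{-\frac34+C\eps^2})
\end{equation}
in $L^\infty$ as $t\to\infty$. Every $W\in C_c^\infty$ which is small in $H^3\cap H^{0,3}$ occurs in this way.
\item[(ii)] Suppose that \eqref{ODE} is not stable. Then there are data $u_{0,n}\to0$ in $\cS$ whose solutions satisfy $\sup_t\|u_n(t)\|_{L^2}\to\infty$. Moreover, $\sup_{t<T_{\max}}\|u(t)\|_{L^2}=\infty$ for all $u_0$ in a dense $G_\delta$ subset of $H^{0,1}$.
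\end{enumerate}
\end{theorem}

\begin{remark}
The global existence and the asymptotics in (i) are essentially known (see \cite{KS,M2}). We include a short proof for completeness.
\end{remark}

We turn to \eqref{two}. For real coefficients, the map $z(\theta)\mapsto\ol{z(-\theta)}$ preserves \eqref{sphere} and changes the sign of $g$. Hence $\Lambda\ge0$, and all stable real systems lie in the exceptional set of Theorem \ref{T1}. They need a finer analysis. Following \cite{MSU}, let
\[
\cC=\begin{pmatrix}
c_2-c_3&-c_1+c_8-c_9&-c_7\\
c_5&-c_3+c_{11}&-c_9\\
c_6&-c_4+c_5+c_{12}&-c_{10}+c_{11}
\end{pmatrix}.
\]
We let $\cC$ act on real row vectors. Put $Q(\rho)=4\rho_1\rho_3-\rho_2^2$, and write $Q(\cdot,\cdot)$ for the associated symmetric bilinear form. Consider the following conditions.
\begin{enumerate}
\item[(B)] $\bv\cC=\mu\bv$ for some real $\mu\ne0$ and some $\bv$ with $Q(\bv)>0$.
\item[(C1)] All eigenvalues of $\cC$ are real, and $\bv\cC=\mu\bv$ for some $\mu\ne0$ and some $\bv\neq0$ with $Q(\bv)=0$.
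\item[(C2)] For some $\bw$, the vector $\bv=\bw\cC$ satisfies $\bv\cC=0$, $Q(\bv)\ge0$ and $Q(\bv,\bw)\ne0$.
\item[(C3)] For some $\bp$, the vectors $\bw=\bp\cC$ and $\bv=\bw\cC$ satisfy $\bv\ne0$, $\bv\cC=0$, $Q(\bv)=Q(\bv,\bw)=0$ and $Q(\bw)+Q(\bp,\bv)\ge0$.
\end{enumerate}

\begin{theorem}\label{T3}
Let $F$ be of the form \eqref{two}.
\begin{enumerate}
\item[(i)] The system \eqref{ODE} is stable if and only if none of {\rm(B), (C1), (C2), (C3)} holds. In that case each nonzero solution of \eqref{ODE}, and hence each nonzero profile in \eqref{asym}, has one of the forms
\[
\alpha(s)=e^{-i\omega s}P(s),\qquad\text{or}\qquad \alpha(s)=e^{-i(\omega+o(1))s}(z_\infty+o(1))\quad(s\to\infty).
\]
Here the phases are real, $P$ is periodic, $z_\infty\ne0$, and $F(z_\infty)=\omega z_\infty$.
\item[(ii)] If {\rm(B)} holds, then $\Lambda(F)>0$. Thus arbitrarily small Schwartz data lead to blow-up in finite time.
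\item[(iii)] Suppose that $\det\cC\ne0$ and that $Q(\bv)\ne0$ for every real left eigenvector $\bv$ of $\cC$. This excludes a closed null subset of $\R^{12}$. Then \eqref{NLS} has global solutions for all sufficiently small $u_0\in H^{0,1}$ if and only if $Q(\bv)<0$ for every real left eigenvector $\bv$.
\end{enumerate}
\end{theorem}

\begin{remark}
If $\Lambda(F)=0$ and \eqref{ODE} is not stable, then Theorem \ref{T2} shows that generic small solutions are unbounded in $L^2$. We do not decide whether this happens in finite or in infinite time. In the family \eqref{two}, this question remains only for systems which satisfy one of (C1)--(C3) but not (B). The examples of slow decay in \cite{MSU,KMSU,MSU3} are of this kind.
\end{remark}

Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections 2, 3 and 4, respectively. Section 3 uses only the preliminaries from Section 2. Appendix A contains examples.

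\section{Proof of Theorem \ref{T1}}

\subsection{Preliminaries}
Put $f=-iF$ and $\Sigma^m=H^m\cap H^{0,m}$ for $m\ge1$. We often use the scaling
\begin{equation}\label{scale}
\Phi_s(\lambda z)=\lambda\Phi_{|\lambda|^2s}(z),\qquad\lambda\in\C.
\end{equation}

We recall the local theory, which follows from the Strichartz estimates (see \cite{Caz}). For $u_0\in L^2$ there is a unique maximal solution in $C_tL^2\cap L^4_{t,\rm loc}L^\infty$. It depends continuously on $u_0$, and its $L^2$ norm diverges if $T_{\max}<\infty$. If a function is bounded in $L^\infty_tL^2\cap L^4_tL^\infty$ on $[0,T]$ and solves \eqref{NLS} up to an error which is small in $L^1_tL^2$, in terms of $T$ and this bound, then the solution with the same data exists on $[0,T]$ and is close to it in $L_t^\infty L^2$. The $\Sigma^m$ norms and $\|u\|_{L^2}+\|(x+it\pt_x)u\|_{L^2}$ remain finite if they are initially finite. A solution which is small in $L^2$ at $t=0$ or at $t=1$ exists on $[0,1]$, and each of these norms changes there by a bounded factor.

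For $t\ge1$ we write $u(t,x)=t^{-1/2}e^{ix^2/2t}v(\log t,x/t)$. Then \eqref{NLS} becomes
\begin{equation}\label{veq}
\pt_sv=\tfrac i2e^{-s}\pt_y^2v+f(v),\qquad s\ge0.
\end{equation}
We have $\|v\|_{L^2}=\|u\|_{L^2}$, $\|\pt_yv\|_{L^2}=\|(x+it\pt_x)u\|_{L^2}$ and $\|v(0)\|_{\Sigma^m}\sim\|u(1)\|_{\Sigma^m}$. It therefore suffices to study \eqref{veq}.

The operators $e^{i\theta\pt_y^2}$ are unitary on $H^m$ and, for $|\theta|\le1$, uniformly bounded on $\Sigma^m$. The tame product estimate and $\|R\|_{L^\infty}^2\lesssim\|R\|_{L^2}\|R\|_{\Sigma^m}$ give, with $L=\|A\|_{L^\infty}+\|R\|_{L^\infty}$,
\begin{equation}\label{tame}
\begin{aligned}
\|f(A)\|_{Y}&\le C_m\|A\|_{L^\infty}^2\|A\|_{Y}\qquad(Y=H^m,\ \Sigma^m),\\
\|f(A+R)-f(A)\|_{L^2}&\le CL^2\|R\|_{L^2},\\
\|f(A+R)-f(A)\|_{\Sigma^m}&\le C_m\big(L^2\|R\|_{\Sigma^m}+\|A\|_{\Sigma^m}^2\|R\|_{L^2}\big).
\end{aligned}
\end{equation}

\subsection{A blow-up solution of the limit ODE system}
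For a solution $z$ of \eqref{sphere}, let
\[
\gamma(\theta)=\int_0^\theta g(z(\theta'))\,d\theta',\qquad s(\theta)=\int_0^\theta e^{-2\gamma(\theta')}\,d\theta'.
\]
Then $\Phi_{s(\theta)}(z(0))=e^{\gamma(\theta)}z(\theta)$. We have the standard formula
\begin{equation}\label{Lam}
\Lambda(F)=\lim_{T\to\infty}\frac1T\max_{|z(0)|=1}\gamma(T)=\inf_{T>0}\frac1T\max_{|z(0)|=1}\gamma(T).
\end{equation}
Indeed, the maximum is subadditive in $T$, and it dominates $T\int g\,d\mathfrak m$ for every invariant $\mathfrak m$. Conversely, weak limits of the time averages along maximizing trajectories are invariant measures.

We identify $\C^N$ with $\R^{2N}$, and $Df$ denotes the real derivative.

\begin{lemma}\label{Lode}
Let $\Lambda=\Lambda(F)>0$. There is a solution of $a'(r)=-f(a(r))$ on $(0,2]$ with $|a(r)|=r^{-1/2+o(1)}$ as $r\downarrow0$ which has the following properties. The equation $\varphi'=-Df(a)\varphi$ has a fundamental matrix with columns $\varphi_k$, whose inverse has rows $\varphi_k^*$, such that for some $b_k\in\R$ and every $\eta>0$,
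\begin{equation}\label{reg}
|a(r)|\le C_\eta r^{-\frac12-\eta},\qquad|\varphi_k(r)|\le C_\eta r^{b_k-\eta},\qquad|\varphi_k^*(r)|\le C_\eta r^{-b_k-\eta}.
\end{equation}
Furthermore, for $X\in\{a,\varphi_k,\varphi_k^*\}$ and $j\ge0$,
\begin{equation}\label{ana}
|X^{(j)}(r)|\le2|X(r)|\,j!\,(c_\eta r^{1+2\eta})^{-j}.
\end{equation}
\end{lemma}

\begin{proof}
By the ergodic decomposition, $\Lambda$ is attained by an ergodic measure. We apply Birkhoff's theorem to $g$, and Oseledets' theorem \cite{Os} to the linear system $d\varphi/d\theta=Df(z(\theta))\varphi$, whose coefficients are bounded. For almost every $z(0)$ we get $\gamma(\theta)=\Lambda\theta+o(\theta)$ and a fundamental matrix $\Psi=(\varphi_k)$ with
\[
\log|\varphi_k|=\lambda_k\theta+o(\theta),\qquad\log|\det\Psi|=\sum_k\lambda_k\theta+o(\theta)
\]
as $\theta\to\infty$. Cramer's rule gives $|\varphi_k^*|\le e^{-\lambda_k\theta+o(\theta)}$.

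Introduce the variable $r=\int_\theta^\infty e^{-2\gamma}\,d\theta'=e^{-2\Lambda\theta+o(\theta)}$ and set $a(r)=e^{\gamma(\theta)}z(\theta)$. Then $a'=-f(a)$. Since $Df$ is homogeneous of degree two, the linear system becomes $d\varphi/dr=-Df(a)\varphi$. By \eqref{scale} we may assume that the range of $r$ contains $(0,2]$. This proves \eqref{reg} with $b_k=-\lambda_k/(2\Lambda)$.

Finally, $f$ is a real homogeneous cubic polynomial map. By Picard iteration, $X$ extends holomorphically to a disc of radius $c|a(r)|^{-2}$ about $r$, where it is bounded by $2|X(r)|$. Cauchy's estimates give \eqref{ana}.
\end{proof}

\subsection{An approximate solution}
Let $\nu$ be any real continuous function on $[0,1]$ with $|\nu|\le1$. We consider
\begin{equation}\label{Veq}
\mathcal E(V):=\pt_\sigma V+i\nu(\sigma)\pt_y^2V+f(V)=0,
\end{equation}
where $\sigma$ is the time remaining until blow-up. \emph{All constants below are independent of $\nu$.} We fix
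\[
B=1+\max_k|b_k|,\qquad\eta=\frac1{200B}.
\]

\begin{proposition}\label{Papp}
There are $\sigma_0\in(0,1)$ and a continuous, piecewise $C^1$ map $A:(0,\sigma_0]\to\cS$ such that $A(\sigma,y)=a(\sigma)$ for $|y|\le1$ and, for every $m$,
\[
\|A(\sigma)\|_{L^\infty}^2\le C\sigma^{-1-\eta/2},\quad
\|A(\sigma)\|_{\Sigma^m}\le C_m\sigma^{-C_m},\quad
\|\mathcal E(A)(\sigma)\|_{\Sigma^m}\le C_me^{-\sigma^{-\eta}}.
\]
\end{proposition}

\begin{proof}
We construct a function which equals $a(\sigma)$ for $y\le0$, and then reflect it.

\emph{Step 1: Gevrey norms.}
For a smooth function $\phi$ and $h>0$, let
\[
[\phi]_h(y)=\sum_{j\ge0}\frac{h^j|\pt_y^j\phi(y)|}{(j!)^3}.
\]
This quantity increases with $h$, and $[\phi_1\phi_2]_h\le[\phi_1]_h[\phi_2]_h$ by the Leibniz rule.

Let $\psi(y)=e^{-1/y}$ for $y>0$ and $\psi(y)=0$ for $y\le0$. Cauchy's estimate on a disc of radius $cy$ about $y$, together with $y^{-j}e^{-\eta/2y}\le(2/\eta)^jj!$, gives
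\begin{equation}\label{psi}
|\psi^{(j)}|\le C^j(j!)^2\psi^{1-\eta}.
\end{equation}
For $0<\sigma<1$ we put $r=\sigma+\psi(y)$ and
\[
h(\sigma,y)=\begin{cases}h_0&\text{if }\psi(y)\le\sigma^{1+4\eta},\\ h_0\sigma^{3\eta}&\text{otherwise},\end{cases}
\]
where $h_0>0$ is a small constant. The function $h$ is nondecreasing in $\sigma$ and nonincreasing in $y$. In both cases of the definition we have $h\psi^{1-\eta}\le h_0r^{1+2\eta}$. By \eqref{psi}, for small $h_0$,
\[
\sum_{j\ge1}\frac{h^j|\psi^{(j)}(y)|}{(j!)^3}\le\tfrac12c_\eta r^{1+2\eta}.
\]
Substituting $\psi-\psi(y)$ into the Taylor series of $X$ at $r$ and using \eqref{ana}, we obtain
\begin{equation}\label{comp}
[X(\sigma+\psi)]_{h(\sigma,y)}(y)\le4|X(r)|,\qquad X\in\{a,\varphi_k,\varphi_k^*\}.
\end{equation}

Choose two cutoff functions $\chi,\zeta$ whose $j$-th derivatives are bounded by $C^{j+1}(j!)^2$. We require that $\chi=1$ on $(-\infty,1]$, $\chi=0$ on $[2,\infty)$, $\zeta=1$ on $(-\infty,\frac1{1+5\eta}]$ and $\zeta=0$ on $[\frac1{1+4\eta},\infty)$. Set $K(\sigma,y)=\zeta(y\log\frac1\sigma)$. After decreasing $h_0$,
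\begin{equation}\label{K}
[K(\sigma)]_{h_0}\le C\exp\big(Ch_0\log\tfrac1\sigma\big)\le C\sigma^{-\eta}.
\end{equation}
Note that $K=0$ on the open set $\{\psi>\sigma^{1+4\eta}\}$ and $K=1$ on the open set $\{\psi<\sigma^{1+5\eta}\}$.

\emph{Step 2: The linearized ODE.}
Write $r'=\sigma'+\psi(y)$ and define
\[
G(\sigma,\sigma',y)=\sum_k\Big(\mathbf 1_{\{b_k<\eta\}}K(\sigma',y)-\mathbf 1_{\{\sigma'>\sigma\}}\Big)\varphi_k(r)\varphi_k^*(r').
\]
Since $\sum_k\varphi_k(r)\varphi_k^*(r)$ is the identity, $Z=\int_0^{\sigma_0}G(\sigma,\sigma',y)\phi(\sigma',y)\,d\sigma'$ solves $\pt_\sigma Z+Df(a(r))Z=\phi$. We claim that, unless $G(\sigma,\sigma',\cdot)$ vanishes near $y$,
\begin{equation}\label{G}
h(\sigma,y)\le h(\sigma',y)\qquad\text{and}\qquad[G(\sigma,\sigma')]_{h(\sigma,y)}(y)\le C(\sigma')^{-1/10}.
\end{equation}
If $\sigma'>\sigma$, the first inequality follows from monotonicity. If $\sigma'\le\sigma$, then $K(\sigma',\cdot)$ does not vanish identically near $y$, so $h(\sigma',y)=h_0$. In both cases \eqref{reg} and \eqref{comp} yield
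\[
[\varphi_k(r)\varphi_k^*(r')]_{h(\sigma,y)}\le C(r/r')^{b_k-\eta}(\sigma')^{-2\eta}.
\]
Three kinds of terms occur in $G$. If $\sigma'\le\sigma$ and $b_k<\eta$, or if $\sigma'>\sigma$ and $b_k\ge\eta$, then $(r/r')^{b_k-\eta}\le1$. If $\sigma'>\sigma$ and $b_k<\eta$, the coefficient is $K-1$, so we may assume $\psi(y)\ge(\sigma')^{1+5\eta}$. Then $r'/r\le2(\sigma')^{-5\eta}$, and hence $(r/r')^{b_k-\eta}\le C(\sigma')^{-5B\eta}$. Together with \eqref{K} and $3\eta+5B\eta\le1/10$, this proves \eqref{G}.

\emph{Step 3: A one-sided substitute for $\pt_y^2$.}
By Markov's inequality, every polynomial $p$ of degree at most $n$ satisfies $|p''(0)|\le4n^4\max_{[0,1]}|p|$. The Hahn--Banach theorem therefore gives a signed measure $\mathfrak n_n$ on $[0,1]$, of total variation at most $4n^4$, with $\int p\,d\mathfrak n_n=p''(0)$ for all such $p$. Let
\[
n=\lceil\sigma^{-\eta}\rceil\ge2,\qquad\ell=\sigma^{6\eta},\qquad
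D_\sigma\phi(y)=\ell^{-2}\int_{[0,1]}\phi(y-\ell x)\,d\mathfrak n_n(x).
\]
The operator $D_\sigma$ commutes with $\pt_y$ and agrees with $\pt_y^2$ on polynomials of degree at most $n$. It only uses values to the left of $y$, where $h$ is at least $h(\sigma,y)$. Since $n^4\ell^{-2}\le16\sigma^{-16\eta}$, we get
\begin{equation}\label{D}
[D_\sigma\phi]_{h(\sigma,y)}(y)\le C\sigma^{-1/10}\sup_{y-1\le y'\le y}[\phi]_{h(\sigma,y')}(y').
\end{equation}

\emph{Step 4: The fixed point.}
We look for a solution $U=\chi(y)a(r)+Z$ of
\begin{equation}\label{Ueq}
\pt_\sigma U+i\nu D_\sigma U+f(U)=0.
\end{equation}
With $a=a(r)$, this reads $\pt_\sigma Z+Df(a)Z=\cN(Z)$, where
\[
\cN(Z)=-i\nu D_\sigma(\chi a+Z)-\big\{f(\chi a+Z)-\chi f(a)-Df(a)Z\big\}.
\]
Consider the Banach space of functions on $(0,\sigma_0]\times\R$ which vanish for $y\le0$, are continuous together with all their $y$-derivatives, and have finite norm
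\[
\|Z\|=\sup_{\sigma,y}e^y[Z(\sigma)]_{h(\sigma,y)}(y).
\]
If $Z$ is in this space, then $\cN(Z)=0$ for $y\le0$, because $D_\sigma$ is one-sided and annihilates constants. For $0\le y\le1$, the expression in braces consists of terms of the types $aZZ$ and $ZZZ$, and $[a]_h\le C\sigma^{-1/2-\eta}$. For $y\ge1$ we have $[a]_h\le C$, and every term contains a factor $\chi$ or $Z$. Hence, by \eqref{D}, for $\|Z\|,\|\tilde Z\|\le1$,
\[
e^y[\cN(Z)]_{h(\sigma,y)}\le C\sigma^{-2/3},\qquad
e^y[\cN(Z)-\cN(\tilde Z)]_{h(\sigma,y)}\le C\sigma^{-2/3}\|Z-\tilde Z\|.
\]
By \eqref{G} and $\frac1{10}+\frac23<1$, the map $Z\mapsto\int_0^{\sigma_0}G\,\cN(Z)\,d\sigma'$ is a contraction of the unit ball if $\sigma_0$ is small. Its fixed point gives a solution $U$ of \eqref{Ueq} with $U=a(\sigma)$ for $y\le0$ and
\begin{equation}\label{Ub}
|\pt_y^jU(\sigma,y)|\le C\sigma^{-1}e^{-y}(j!)^3(h_0\sigma^{3\eta})^{-j},\qquad j\ge0.
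\end{equation}
Using \eqref{reg} with $\eta/4$ in place of $\eta$, we also get $|U|^2\le C\sigma^{-1-\eta/2}$.

\emph{Step 5: The error.}
We have $\mathcal E(U)=i\nu(\pt_y^2-D_\sigma)U$. Subtracting from $\pt_y^jU$ its Taylor polynomial of degree $n$ at $y$, we deduce from \eqref{Ub} that
\begin{align*}
|\pt_y^j\mathcal E(U)(\sigma,y)|&\le\frac{4n^4}{\ell^2}\,\frac{\ell^{n+1}}{(n+1)!}\sup_{[y-\ell,y]}|\pt_y^{n+1+j}U|\\
&\le C_j\sigma^{-C_j}e^{-y}\Big(\frac{(n+1)^2\ell}{h_0\sigma^{3\eta}}\Big)^{n+1}.
\end{align*}
The last fraction is at most $9h_0^{-1}\sigma^\eta$, which is at most $e^{-2}$ if $\sigma_0$ is small. So the right side is bounded by $C_je^{-y}e^{-\sigma^{-\eta}}$. The function $A(\sigma,y)=U(\sigma,|y|-1)$ has all the required properties.
\end{proof}

\subsection{Exact solutions}

\begin{proposition}\label{Pex}
There are $\sigma_*>0$ and a bounded subset of $\cS$, both independent of $\nu$, such that \eqref{Veq} has a solution $V\in C((0,\sigma_*];\cS)$ with $V(\sigma_*)$ in this subset and $\|V(\sigma)\|_{L^2}\to\infty$ as $\sigma\downarrow0$.
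\end{proposition}

\begin{proof}
For small $\sigma_1>0$, solve \eqref{Veq} for $\sigma\ge\sigma_1$ with $V(\sigma_1)=A(\sigma_1)$, and let $R=V-A$. As long as $\sigma\le\sigma_0$ and $\|R\|_{L^\infty}\le1$, Duhamel's formula and \eqref{tame} give
\begin{align*}
\|R(\sigma)\|_{L^2}&\le C\int_{\sigma_1}^\sigma\big(\tau^{-1-\eta/2}\|R\|_{L^2}+e^{-\tau^{-\eta}}\big)\,d\tau,\\
\|R(\sigma)\|_{\Sigma^m}&\le C_m\int_{\sigma_1}^\sigma\big(\tau^{-1-\eta/2}\|R\|_{\Sigma^m}+\tau^{-C_m}\|R\|_{L^2}+e^{-\tau^{-\eta}}\big)\,d\tau.
\end{align*}
The Gronwall factor from $\tau$ to $\sigma$ is at most $\exp(C_m\tau^{-\eta/2})$. Therefore
\[
\|R(\sigma)\|_{L^2}\le Ce^{-\frac12\sigma^{-\eta}},\qquad\|R(\sigma)\|_{\Sigma^m}\le C_me^{-\frac14\sigma^{-\eta}}.
\]
The case $m=1$ gives $\|R\|_{L^\infty}\le1/2$ for $\sigma\le\sigma_*$, where $\sigma_*\in(0,\sigma_0]$ is independent of $\sigma_1$ and $\nu$. By continuity, $V$ exists on $[\sigma_1,\sigma_*]$ and all these bounds hold there. The embedding $\Sigma^{m+1}\subset\Sigma^m$ is compact, and \eqref{Veq} bounds $\pt_\sigma V$. By the Arzel\`a--Ascoli theorem we can pass to a limit along a sequence $\sigma_1\to0$. The limit satisfies the same bounds, and $\|V(\sigma)\|_{L^2}\ge|a(\sigma)|-C$.
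\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T1}}]
(i) Let
\[
s_1=2\log\tfrac1\eps,\qquad S=s_1+\sigma_*\eps^{-2},\qquad\nu(\sigma)=\tfrac12\min\{1,e^{(\sigma-\sigma_*)/\eps^2}\},
\]
and let $V$ be given by Proposition \ref{Pex}. For $s\in[s_1,S)$ and $\sigma=\eps^2(S-s)$ we have $\eps^2\nu(\sigma)=\frac12e^{-s}$. So $v(s,y)=\eps V(\eps^2(S-s),y)$ solves \eqref{veq} on $[s_1,S)$. Its $L^2$ norm diverges as $s\uparrow S$, and $\|v(s_1)\|_{\Sigma^m}\le C_m\eps$.

We continue $v$ backward. By \eqref{tame},
\[
\|v(s)\|_{H^1}\le C\eps+C\int_s^{s_1}\|v(s')\|_{H^1}^3\,ds'.
\]
Since $\eps^2s_1\to0$ as $\eps\to0$, the solution exists on $[0,s_1]$ and is $O(\eps)$ in $H^1$ there. Thus $\int_0^{s_1}\|v\|_{L^\infty}^2ds\le1$ for small $\eps$, and \eqref{tame} gives $\|v(0)\|_{\Sigma^m}\le C_m\eps$ for all $m$. Solving \eqref{NLS} from $t=1$ back to $t=0$, we obtain $\|u_0\|_{\Sigma^m}\le C_m\eps$ and $T_{\max}=e^S$.

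(ii) By \eqref{Lam}, there are $c,C>0$ such that $\gamma(\theta)-\gamma(\theta')\le C-c(\theta-\theta')$ for $\theta\ge\theta'$, along every trajectory. Hence $s(\theta)\to\infty$, $e^{\gamma(\theta)}\lesssim1$, and
\[
s(\theta)e^{2\gamma(\theta)}=\int_0^\theta e^{2(\gamma(\theta)-\gamma(\theta'))}\,d\theta'\lesssim1.
\]
By \eqref{scale}, \eqref{ODE} is stable and $|\Phi_s(z)|\lesssim s^{-1/2}$. The claim follows from Theorem \ref{T2} (i).

(iii) Adding $i\kappa|z|^2z$ to $F$, with $\kappa\in\R$, leaves \eqref{sphere} unchanged and adds $\kappa$ to $g$. So it adds $\kappa$ to $\Lambda$. By \eqref{Lam}, $\Lambda$ is upper semicontinuous in the coefficients. Hence $\{\Lambda=0\}$ is a Borel set which meets each line of a parallel family in one point, and it is null by Fubini's theorem. It lies in the boundary of the open set $\{\Lambda<0\}$, so it is nowhere dense. The equivalence follows from (i), Lemma \ref{Lode}, and (ii) with its proof.
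\end{proof}

\section{Proof of Theorem \ref{T2}}

We first show that small solutions of the limit ODE system are followed by solutions of \eqref{veq}.

\begin{lemma}\label{Lback}
For each $m\ge1$ there are $\delta_m,\eps_m,C_m>0$ with the following property. Let $W\in C_c^\infty$ with $\eps=\|W\|_{\Sigma^{m+2}}\le\eps_m$. Suppose that $A(s,y)=\Phi_s(W(y))$ is defined and satisfies $|A|\le\delta_m$ for $0\le s\le S$. Then the solution of \eqref{veq} with $v(S)=A(S)$ exists on $[0,S]$, and
\[
\|v(s)-A(s)\|_{\Sigma^m}\le C_m\eps e^{-7s/10}.
\]
\end{lemma}

\begin{proof}
Write $\delta=\delta_m$, and take it so small that all the rates $C\delta^2$ below are at most $1/10$. By \eqref{tame}, $\|A(s)\|_{\Sigma^{m+2}}\le\eps e^{C\delta^2s}$. The difference $R=v-A$ satisfies
\[
\pt_sR=\tfrac i2e^{-s}\pt_y^2R+\tfrac i2e^{-s}\pt_y^2A+f(A+R)-f(A),\qquad R(S)=0.
\]
As long as $\|R\|_{L^\infty}\le\delta$, we have
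\[
\|R(s)\|_{L^2}\le C\int_s^S\big(\delta^2\|R\|_{L^2}+\eps e^{-9s'/10}\big)\,ds',
\]
so that $\|R(s)\|_{L^2}\le C\eps e^{-9s/10}$. The last line of \eqref{tame} then gives
\[
\|R(s)\|_{\Sigma^m}\le C\int_s^S\big(\delta^2\|R\|_{\Sigma^m}+\eps e^{-7s'/10}\big)\,ds'.
\]
Gronwall's inequality gives the stated bound. For small $\eps_m$ it implies $\|R\|_{L^\infty}\le\delta/2$, and the lemma follows by continuity.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T2}}]
(i) Let $X=L^2\cap L^\infty$ and $\delta=C_0\eps\ll1$, where $C_0$ is large. The constants below do not depend on $C_0$. Assume that $\|v(s)\|_{L^\infty}\le\delta$ on $[0,S]$. Then $\|v(s)\|_{H^1}\le C\eps e^{C\delta^2s}$ there.

Put $\mathcal U(s)=\exp(\frac i2e^{-s}\pt_y^2)$ and $w=\mathcal Uv$. Then
\[
\pt_sw=f(w)+E,\qquad E=(\mathcal U-1)f(v)+f(v)-f(w).
\]
Plancherel's theorem and the Cauchy--Schwarz inequality give $\|(\mathcal U(s)-1)\phi\|_X\le Ce^{-s/4}\|\phi\|_{H^1}$. Hence, with $\beta=\frac14-C\delta^2$,
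\[
\|v-w\|_X\le C\eps e^{-\beta s},\qquad\|w\|_{L^\infty}\le2\delta,\qquad\|E\|_X\le C\delta^2\eps e^{-\beta s}.
\]
Let $A_S(s)=\Phi_{s-S}(w(S))$ for $s\le S$. As long as $|A_S|\le3\delta$, Gronwall's inequality backward in time gives
\begin{equation}\label{shadow}
\|A_S(s)-w(s)\|_X\le\int_s^Se^{C\delta^2(s'-s)}\|E(s')\|_X\,ds'\le C\delta^2\eps e^{-\beta s}.
\end{equation}
So $A_S$ exists on $[0,S]$ and $\|A_S(0)\|_X\le C\eps$. Since $w(S)=\Phi_S(A_S(0))$, stability yields $\|v(S)\|_X\le C_1\eps$. If $C_0\ge2C_1$, this improves the assumption. Therefore $v$ is global and is $O(\eps)$ in $X$.

For $S<S'$, \eqref{shadow} gives
\[
\|A_S(0)-A_{S'}(0)\|_X\le e^{C\delta^2S}\|w(S)-A_{S'}(S)\|_X\le C\eps e^{-S/5}.
\]
Thus $A_S(0)$ converges to some $W\in X$. Letting $S\to\infty$ in \eqref{shadow}, we obtain $\|v(s)-\Phi_s(W)\|_X\le C\eps e^{-\beta s}$, which proves \eqref{asym}.

Conversely, let $W\in C_c^\infty$ be small in $\Sigma^3$. By stability, Lemma \ref{Lback} with $m=1$ applies for every $S$. Along a sequence $S\to\infty$ the values $v(0)$ converge weakly in $\Sigma^1$ and strongly in $L^2$. By continuous dependence, the solution with the limiting data satisfies the bound of the lemma for all $s\ge0$.

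(ii) Fix $m$. Choose $\chi\in C_c^\infty$ with $0\le\chi\le1$ and $\chi=1$ on an interval of length $(m/\delta_m)^2$. Since \eqref{ODE} is not stable, \eqref{scale} shows that there are arbitrarily small $z$ for which $|\Phi_s(z)|$ reaches $\delta_m$ at a first time $S>0$. Let $W=\chi z$. Then $\Phi_s(W)=\chi\Phi_{\chi^2s}(z)$ is bounded by $\delta_m$ on $[0,S]$. If $z$ is small enough, Lemma \ref{Lback} gives a Schwartz solution with $\|u_0\|_{\Sigma^m}\le1/m$ and $\|u(e^S)\|_{L^2}\ge m$. This proves the first assertion.

For $k\ge1$, let $\mathcal O_k$ be the set of $u_0\in H^{0,1}$ such that $\|u(t)\|_{L^2}>k$ for some $t\in[0,T_{\max})$. It is open. By Baire's theorem it suffices to show that it is dense. Let $u_0\notin\mathcal O_k$, so that $u$ is global and $\|u(t)\|_{L^2}\le k$. By the first assertion there is a solution $\tilde u$, with arbitrarily small data in $H^{0,1}$, such that $\|\tilde u(T)\|_{L^2}>3k$ for some $T$. For $\xi\in\R$, the function
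\[
\tilde u^\xi(t,x)=e^{i(\xi x-\xi^2t/2)}\tilde u(t,x-\xi t)
\]
is also a solution, and its data have the same $H^{0,1}$ norm. We have
\[
|F(u+\tilde u^\xi)-F(u)-F(\tilde u^\xi)|\lesssim|u|^2|\tilde u^\xi|+|u||\tilde u^\xi|^2.
\]
Since $u,\tilde u\in L^3([0,T];L^6)$, the right side tends to zero in $L^1([0,T];L^2)$ as $\xi\to\infty$, by dominated convergence. For large $\xi$, the solution with data $u_0+\tilde u^\xi(0)$ therefore exists on $[0,T]$ and has $L^2$ norm greater than $k$ at time $T$. These data belong to $\mathcal O_k$.
\end{proof}

\section{Proof of Theorem \ref{T3}}

\subsection{Reduction to a linear flow}
For a solution $\alpha$ of \eqref{ODE}, let
\[
\rho=(|\alpha_1|^2,\,2\Re(\ol{\alpha_1}\alpha_2),\,|\alpha_2|^2),\qquad I=2\Im(\ol{\alpha_1}\alpha_2).
\]
Then $I^2=Q(\rho)$, and $\rho$ belongs to the closed convex cone $\cK=\{Q\ge0,\ \rho_1+\rho_3\ge0\}$. Every such pair $(\rho,I)$ comes from some $\alpha\in\C^2$, which is unique up to a phase. On $\cK$ we have $|\rho|\sim\rho_1+\rho_3=|\alpha|^2$. A direct computation gives
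\begin{equation}\label{quad}
\frac{d\rho}{ds}=I\rho\,\cC,\qquad\frac{dI}{ds}=Q(\rho,\rho\,\cC).
\end{equation}
The first identity is due to \cite{MSU} (see \cite{M2} for this normalization). The second follows by differentiating $I^2=Q(\rho)$ and dividing by the polynomial $I$.

Put $\tau(s)=\int_0^sI\,ds'$ and $q(\tau)=Q(\rho(0)e^{\tau\cC})$. Then \eqref{quad} becomes
\begin{equation}\label{newton}
\rho(s)=\rho(0)e^{\tau(s)\cC},\qquad\dot\tau^2=q(\tau),\qquad\ddot\tau=\tfrac12q'(\tau).
\end{equation}
Thus $(\rho,I)$ is found by one quadrature, for every choice of the coefficients.

An \emph{arc} is a curve $\tau\mapsto\rho_0e^{\tau\cC}$, defined on an interval, along which $Q>0$. Its \emph{length} is the length of that interval. After a change of sign we may assume that it lies in the interior of $\cK$.

\begin{lemma}\label{Larc}
The system \eqref{ODE} is stable if and only if there is $M$ such that $|\rho|\le M|\tilde\rho|$ whenever $\rho$ and $\tilde\rho$ lie on the same arc.
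\end{lemma}

\begin{proof}
We have $q\ge0$ on the range of $\tau(s)$. A zero of $q$ in the interior of this range would be a double zero, and $\tau(s)$ would then be constant by uniqueness in \eqref{newton}. Hence $\rho(s)$ is either constant or stays in the closure of one arc. Conversely, $q$ has a positive lower bound on a compact piece of an arc. A solution therefore runs through this piece in finite time, in either direction according to the sign chosen for $I(0)$.
\end{proof}

\subsection{Classification of stable systems}

\begin{lemma}\label{Lun}
Each of {\rm(B), (C1), (C2), (C3)} implies that \eqref{ODE} is not stable.
\end{lemma}

\begin{proof}
Under (B), $e^{\mu\tau}\bv$ is an unbounded arc. Under (C2),
\[
Q(\bw e^{\tau\cC})=Q(\bw)+2\tau Q(\bv,\bw)+\tau^2Q(\bv)
\]
is positive on a half-line, which again gives an unbounded arc.

Under (C3), the vectors $\bp,\bw,\bv$ form a basis, so $Q(\bp,\bv)\ne0$ because $Q$ is nondegenerate. Adding a multiple of $\bv$ to $\bp$ preserves (C3) and allows us to assume $Q(\bp)>0$. Then
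\[
Q(\bp e^{\tau\cC})=Q(\bp)+2\tau Q(\bp,\bw)+\tau^2\big(Q(\bw)+Q(\bp,\bv)\big)
\]
is positive on a half-line, and the corresponding arc is unbounded.

Under (C1), the functions $\tau\mapsto Q(\bv,\bw e^{\tau\cC})$, $\bw\in\R^3$, form a nonzero space on which $d/d\tau$ acts with real eigenvalues. Hence $Q(\bv,\bw e^{\tau\cC})=e^{\lambda\tau}$ for some $\bw$ and some real $\lambda$. For fixed $T$ and small $\delta>0$,
\[
Q\big((\bv+\delta\bw)e^{\tau\cC}\big)=2\delta e^{(\mu+\lambda)\tau}+O(\delta^2)>0\qquad(0\le\tau\le T).
\]
As $\delta\to0$, the ratio of the norms of the two ends of this arc tends to $e^{\mu T}$. Since $T$ is arbitrary, the condition of Lemma \ref{Larc} fails.
\end{proof}

\begin{lemma}\label{Lst}
If none of {\rm(B), (C1), (C2), (C3)} holds, then \eqref{ODE} is stable.
\end{lemma}

\begin{proof}
We verify the condition of Lemma \ref{Larc}. It is automatic for arcs whose length is below a fixed bound. Implicit constants do not depend on the arc.

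\emph{Case 1: $\cC$ has eigenvalues $a\pm ib$ with $b>0$.}
Let $\bv\cC=\mu\bv$ with $\mu$ real and $\bv\ne0$. Write $\rho=x\bv+\rho'$, where $\rho'$ lies in the complementary invariant plane. With $T=\pi/b$ we have
\[
e^{aT}\rho+\rho e^{T\cC}=(e^{aT}+e^{\mu T})x\bv.
\]
If both $\rho$ and $\rho e^{T\cC}$ lie in the interior of $\cK$, then so does this vector. Hence $Q(\bv)>0$, and $\mu=0$ since (B) fails. So $x$ is constant along the flow. Taking the sum of the first and third components, we see that $|\rho|\sim|\rho e^{T\cC}|\sim|x|$. Every point of an arc of length greater than $2T$ belongs to such a pair. This settles Case 1.

From now on all eigenvalues are real. Since (B) and (C1) fail, every left eigenvector in $\cK$ belongs to $\cK_0=\{\bv\in\cK:\bv\cC=0\}$. Let $\mathcal R=\R^3\cC$ be the range of $\cC$.

\emph{Case 2: $\cK_0\cap\mathcal R=\{0\}$.}
By separation of convex sets, there is a linear functional $L$ which vanishes on $\mathcal R$ and is positive on $\cK_0\setminus\{0\}$. (Take $L=0$ if $\cK_0=\{0\}$.) It is constant on every arc.

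We claim that $L(\rho)>0$ if $\rho\ne0$ and $\rho e^{\tau\cC}\in\cK$ for all $\tau\ge0$, or for all $\tau\le0$. By the Jordan form, along this half-line
\begin{equation}\label{lead}
\rho e^{\tau\cC}=|\tau|^je^{\mu\tau}(\bv+o(1)),\qquad\bv\ne0,\quad\bv\cC=\mu\bv,\quad\bv\in\R^3(\cC-\mu)^j.
\end{equation}
Then $\bv\in\cK$, so $\mu=0$. Since $\bv\notin\mathcal R$, we also have $j=0$. Hence $L(\rho)=L(\bv)>0$, as claimed.

By compactness, there is then $T>0$ such that $L(\rho)\ge|\rho|/T$ whenever $\rho e^{\tau\cC}\in\cK$ on $[0,T]$ or on $[-T,0]$. Thus $|\rho|\sim L(\rho)$ on every arc of length greater than $2T$.

\emph{Case 3: there is $\bv=\bw\cC\in\cK_0\setminus\{0\}$.}
Since (C2) fails for both $\bw$ and $\bw+\bv$, we have $Q(\bv,\bw)=Q(\bv)=0$. The vectors $\bv,\bw$ are independent and span the $Q$-orthogonal complement of $\bv$. As $Q$ has signature $(+,-,-)$, we have $Q(\bw)<0$, and we normalize $Q(\bw)=-1$. Also $Q(\rho,\bv)>0$ in the interior of $\cK$. The eigenvalues of $\cC$ are $0,0,\mu$. Below we complete $\bv,\bw$ to a basis by a vector $\bp$ with $Q(\bp,\bv)=1$, and write $\rho=x\bp+y\bw+z\bv$. Then $x>0$ on arcs. A prime denotes $d/d\tau$.

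Suppose that $\mu\ne0$. Take $\bp$ with $\bp\cC=\mu\bp$. Then $Q(\bp)=-\kappa<0$. Adding a multiple of $\bv$ to $\bw$, we arrange $Q(\bp,\bw)=0$. On an arc,
\[
x'=\mu x,\qquad y'=0,\qquad z'=y,\qquad2xz>\kappa x^2+y^2.
\]
The inequality gives $z\sim|\rho|$. The variation of $\log z$ along the arc is at most
\[
\int\frac{2|y|x}{\kappa x^2+y^2}\,d\tau\le\frac1{|\mu|}\int_0^\infty\frac{2|y|}{\kappa x^2+y^2}\,dx\le\frac{\pi}{|\mu|\sqrt\kappa},
\]
which is the required bound.

Suppose that $\mu=0$. Take $\bp$ with $Q(\bp)=Q(\bp,\bw)=0$. We have $\bp\cC=a\bw+b\bv$ for some $a,b\in\R$, and on an arc
\[
x'=0,\qquad y'=ax,\qquad z'=y+bx,\qquad2xz>y^2.
\]
If $a=0$, then the vector $\bp+(1-b)\bw$ satisfies (C2). If $0<a\le1$, then $\bp$ satisfies (C3), because $Q(\bp\cC)+Q(\bp,\bp\cC^2)=a-a^2$. Hence $a<0$ or $a>1$. The quantities $x$ and
\[
H=z-\frac{(y+bx)^2}{2ax}
\]
are constant on the arc. From $y^2<2xz$ and $1/a<1$ we obtain $|H|\le C(x+z)$ and $H\ge cz-Cx$ with $c>0$. Therefore $|\rho|\sim x+z\sim x+|H|$.
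\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T3}}]
(i) The criterion follows from Lemmas \ref{Lun} and \ref{Lst}. Let \eqref{ODE} be stable and $\alpha\ne0$. By Lemma \ref{Larc} and its proof, $\alpha$ exists on $\R$ and $|\rho(s)|\sim|\rho(0)|$. We show that $(\rho,I)$ is periodic or converges as $s\to\infty$.

If $\dot\tau$ vanishes at two different times, then $\tau$ is even about each of them by \eqref{newton}, and so it is periodic. Otherwise $I=\dot\tau$ eventually has a fixed sign. If $\tau$ has a finite limit, then $(\rho,I)$ converges. It remains to consider an arc of infinite length on which $|\rho|\sim|\rho(0)|$. If the eigenvalues are real, this forces $j=\mu=0$ in \eqref{lead}, so $(\rho,I)$ converges. Otherwise Case 1 above shows that $x$ is constant. The component $\rho'$ then moves on a bounded spiral, so it either tends to zero or is periodic in $\tau$. In the latter case $q$ is positive and periodic, and $(\rho,I)$ is periodic in $s$.

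If $(\rho,I)$ has period $T$, then $\alpha(T)=e^{-i\omega T}\alpha(0)$ for some real $\omega$, and $e^{i\omega s}\alpha(s)$ is periodic by \eqref{scale}. If $(\rho,I)$ converges, its limit is a nonzero equilibrium of \eqref{quad}. A corresponding vector $z_\infty$ moves only by a phase, so $F(z_\infty)=\omega z_\infty$ with $\omega$ real. For large $s$ let $\vartheta(s)$ be a continuous branch of $-\arg\sum_j\alpha_j(s)\ol{z_{\infty,j}}$. Then $e^{i\vartheta}\alpha\to z_\infty$, and \eqref{ODE} gives $\vartheta'\to\omega$.

(ii) We may assume $\bv\in\cK$. Take $\rho(0)=\bv$ and $I(0)=\operatorname{sign}(\mu)\sqrt{Q(\bv)}$. By \eqref{quad}, $(\rho,I)(s)=\lambda(s)(\rho,I)(0)$, where $\lambda'=|\mu|\sqrt{Q(\bv)}\,\lambda^2$ and $\lambda(0)=1$. Since $\frac d{ds}|\alpha|^2=2g(\alpha/|\alpha|)|\alpha|^4$, the function $g$ is a positive constant along the corresponding trajectory of \eqref{sphere}. By \eqref{Lam}, $\Lambda(F)>0$, and Theorem \ref{T1} (i) applies.

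(iii) The matrices with a left eigenvector on the cone $Q=0$ form the union of a smooth family of seven-dimensional subspaces of $\R^9$, parametrized by a circle. This set and $\{\det\cC=0\}$ are closed and null. So are their preimages under the surjective linear map $(c_j)\mapsto\cC$. Outside them, (C1)--(C3) fail, and (B) holds exactly when some real left eigenvector has $Q>0$. The assertion follows from (i), (ii) and Theorem \ref{T2}.
\end{proof}

\appendix
\section{Examples}

\subsection{A sharp threshold}
For $c\in\R$ consider
\[
F_1=|u_2|^2u_2+c|u_1|^2u_2,\qquad F_2=|u_1|^2u_1,\qquad
\cC=\begin{pmatrix}c&0&-1\\0&0&0\\1&0&0\end{pmatrix}.
\]
The case $c=0$ is the model system of \cite{M2}. Up to multiples, the real left eigenvectors are $(0,1,0)$, with $Q=-1$, and $(\mu,0,-1)$, with $Q=-4\mu$, where $\mu$ is a real root of $\mu^2-c\mu+1=0$. By Theorem \ref{T3}, all small solutions are global and satisfy \eqref{asym} if $c>-2$. If $c\le-2$, there are blow-up solutions with arbitrarily small Schwartz data.

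\subsection{Previously studied systems}
The main system of \cite{MSU} is
\[
F_1=3\lambda_1|u_1|^2u_1,\qquad F_2=\lambda_6(2|u_1|^2u_2+u_1^2\ol{u_2}).
\]
Its matrix is nilpotent, with $\cC_{12}=\lambda_6-3\lambda_1$, $\cC_{23}=-\lambda_6$ and all other entries zero. If these two entries are nonzero, only (C3) can hold, and
\[
Q(\bp\cC)+Q(\bp,\bp\cC^2)=-3(\lambda_6-\lambda_1)(\lambda_6-3\lambda_1)p_1^2.
\]
So the system is then stable exactly when $(\lambda_6-\lambda_1)(\lambda_6-3\lambda_1)>0$. This is the condition under which the free decay rate was obtained in \cite{MSU}. The integrable system $F=-(u_1^2\ol{u_2},\,\ol{u_1}u_2^2)$ of \cite{MSU3} has $\cC=\operatorname{diag}(1,0,-1)$. It satisfies (C1) but not (B).

\begin{thebibliography}{99}
\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes in Mathematics 10, Amer. Math. Soc., 2003.
\bibitem{CHM} T. Cazenave, Z. Han and Y. Martel, \emph{Blowup on an arbitrary compact set for a Schr\"odinger equation with nonlinear source term}, arXiv:1906.02983.
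\bibitem{CMZ} T. Cazenave, Y. Martel and L. Zhao, \emph{Finite-time blowup for a Schr\"odinger equation with nonlinear source term}, Discrete Contin. Dyn. Syst. \textbf{39} (2019), 1171--1183.
\bibitem{HN} N. Hayashi and P. I. Naumkin, \emph{Asymptotics for large time of solutions to the nonlinear Schr\"odinger and Hartree equations}, Amer. J. Math. \textbf{120} (1998), 369--389.
\bibitem{KS} S. Katayama and D. Sakoda, \emph{Asymptotic behavior for a class of derivative nonlinear Schr\"odinger systems}, Partial Differ. Equ. Appl. \textbf{1} (2020).
\bibitem{KM} S. Kawakami and S. Machihara, \emph{Blowup solutions for the nonlinear Schr\"odinger equation with complex coefficient}, arXiv:1905.13037.
\bibitem{Ki} N. Kita, \emph{Existence of blowing-up solutions to some Schr\"odinger equations including nonlinear amplification with small initial data}, OCAMI Preprint Series, 2020.
\bibitem{KMSU} N. Kita, S. Masaki, J. Segata and K. Uriya, \emph{Polynomial deceleration for a system of cubic nonlinear Schr\"odinger equations in one space dimension}, Nonlinear Anal. \textbf{230} (2023).
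\bibitem{LS} C. Li and H. Sunagawa, \emph{On Schr\"odinger systems with cubic dissipative nonlinearities of derivative type}, Nonlinearity \textbf{29} (2016), 1537--1563.
\bibitem{LR} H. Lindblad and I. Rodnianski, \emph{The weak null condition for Einstein's equations}, C. R. Math. Acad. Sci. Paris \textbf{336} (2003), 901--906.
\bibitem{M1} S. Masaki, \emph{Partial classification of the large-time behavior of solutions to cubic nonlinear Schr\"odinger systems}, arXiv:2401.00478.
\bibitem{M2} S. Masaki, \emph{Global existence and large-time behavior of solutions to cubic nonlinear Schr\"odinger systems without coercive conserved quantity}, arXiv:2412.00413.
\bibitem{MSU} S. Masaki, J. Segata and K. Uriya, \emph{Asymptotic behavior in time of solution to system of cubic nonlinear Schr\"odinger equations in one space dimension}, arXiv:2112.06427.
\bibitem{MSU2} S. Masaki, J. Segata and K. Uriya, \emph{Non-polynomial conserved quantities for ODE systems and its application to the long-time behavior of solutions to cubic NLS systems}, arXiv:2501.13398.
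\bibitem{MSU3} S. Masaki, J. Segata and K. Uriya, \emph{Small-data global existence and polynomial $L^2$ growth for an integrable cubic Schr\"odinger system}, arXiv:2612.12237.
\bibitem{Os} V. I. Oseledets, \emph{A multiplicative ergodic theorem. Lyapunov characteristic numbers for dynamical systems}, Trans. Moscow Math. Soc. \textbf{19} (1968), 197--231.
\bibitem{O} T. Ozawa, \emph{Long range scattering for nonlinear Schr\"odinger equations in one space dimension}, Comm. Math. Phys. \textbf{139} (1991), 479--493.
\bibitem{Sh} A. Shimomura, \emph{Asymptotic behavior of solutions for Schr\"odinger equations with dissipative nonlinearities}, Comm. Partial Differential Equations \textbf{31} (2006), 1407--1423.
\bibitem{Su} H. Sunagawa, \emph{Lower bounds of the lifespan of small data solutions to the nonlinear Schr\"odinger equations}, Osaka J. Math. \textbf{43} (2006), 771--789.
\end{thebibliography}

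\end{document}
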